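# Order 2 Summands of the Concordance and Homology Cobordism Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The homology cobordism group of homology 3-spheres has a direct summand isomorphic to $\mathbb Z_2^\infty$. The generators are the 2-fold branched covers of strongly negative amphicheiral knots of Alexander polynomial 1, and these knots generate a $\mathbb Z_2^\infty$ summand of the smooth concordance group. The proof plays an instanton count of flat connections against the arithmetic of their fields of definition.

## 1 Introduction

We work in the smooth category. By results of Fox and Milnor [FM] and Levine [Le], the knot concordance group $\mathcal C$ has a summand $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$ that is detected by Seifert forms. Livingston [Li] emphasized how little this says about the complementary summand, which might contain torsion of any order, or copies of $\mathbb Q/\mathbb Z$. He found a subgroup $\mathbb Z_2^\infty$ among the algebraically slice knots. He also noted that knots of Alexander polynomial 1, which are topologically slice [Fr], had not yet revealed any new group structure.

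Hedden, Kim and Livingston [HKL] later found a subgroup $\mathbb Z_2^\infty$ among the topologically slice knots. Their argument, like Livingston's, uses the first homology of the 2-fold branched cover. When the Alexander polynomial is 1 that cover is a homology sphere, and one is led to the homology cobordism group $\Theta$ of homology 3-spheres.

The group $\Theta$ contains $\mathbb Z^\infty$ [Fu, FS2], even as a summand [DHST], and it is not generated by graph manifolds [MNT]. Whether it has torsion is an old question. Manolescu [Ma] excluded elements of order 2 with Rokhlin invariant 1, and we know of no published example of a nonzero element of finite order.

Here we construct elements of order 2 and prove that they split off. The main result, Corollary 6.3, gives
$$\Theta\cong\mathbb Z^\infty\oplus\mathbb Z_2^\infty\oplus G$$
for some group $G$, together with a $\mathbb Z_2^\infty$ summand of $\mathcal C$ generated by knots of Alexander polynomial 1. In particular, none of these classes of order 2 is twice another class, so none lies in a copy of $\mathbb Z_4$ or $\mathbb Q/\mathbb Z$. The existence of torsion of other orders remains open.

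The examples $Y$ are surgeries on a symmetric two-component link in $\Sigma\,\#-\Sigma$, where $\Sigma$ is a Brieskorn sphere. A homology ball bounded by $Y$ would give a negative definite cobordism from $\Sigma$ to itself. By an argument going back to [Ta, FS2, Fu], and developed in [Da, NST], a certain flat connection on $\Sigma$ then extends in an odd number of ways. If the extensions are nondegenerate, one of them is defined over a field extension of odd degree. Duality for torsion [Mi] forces a certain integer to be a square in that field, and we arrange that it is not.

Two further ideas are needed. Degenerate flat connections are handled by resolving singularities and computing twisted intersection forms over function fields. This step was suggested by the treatment of isotropic sections in [BJ, OT]. To exclude a relation $Y=2Z$, with $Z$ arbitrary, we glue the two copies of $Z$ together and use the deck transformation of the orientation cover.

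## 2 Basic building blocks

Let $P$ be the $(-3,5,7)$ pretzel knot, which has Alexander polynomial 1. Take its mirror image if necessary, so that its 2-fold branched cover $\Sigma=\Sigma(3,5,7)$ is oriented as the link of a singularity. Put $\pi=\pi_1(\Sigma)$.

Connections are $SO(3)$ connections with $w_2=0$ unless stated otherwise, and $\theta$ is the trivial one. We identify a flat connection with its rank 3 local system. The basic instanton on $S^4$ has energy 1.

**Lemma 2.1.** *There is an irreducible flat connection $\alpha$ on $\Sigma$, with $H^*(\Sigma;\alpha)=0$, that has the following properties.*

(a) *Every nonconstant instanton on $\mathbb R\times\Sigma$ has energy at least $\kappa=1/420$. Those of energy $\kappa$ run from $\alpha$ to $\theta$.*

(b) *The instantons of energy $\kappa$ have index 1, and their count modulo translation is odd.*

(c) *Orientation-preserving diffeomorphisms of $\Sigma$ preserve $\alpha$.*

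*Proof.* We extract this from [FS1, FS2]. Irreducible flat connections on $\Sigma$ are acyclic, and their Chern–Simons invariants have the form $e^2/420$ with $e$ prime to 105. The residues $\pm e$ modulo 3, 5 and 7 record the rotation angles of the singular fibers. The parity of $e$ records the holonomy of the regular fiber in the $SU(2)$ lift. These data determine the connection, and they are determined by $e^2$ modulo 420. Thus the Chern–Simons invariant distinguishes flat connections. Since $e^2\equiv1$ modulo 3, parts (a) and (c) follow, with $\alpha$ the connection of invariant $\kappa$, once it is known to exist.

The mapping cylinder of the Seifert fibration is a negative definite orbifold. It carries the Fintushel–Stern moduli space of energy $\kappa$ with limit $\theta$, which has dimension $R(3,5,7)=1$ and exactly one reducible point. There is too little energy for bubbling, so every other end consists of a flat connection on the orbifold and an instanton of energy $\kappa$ on $\mathbb R\times\Sigma$. The number of these ends is odd. This gives the existence of $\alpha$ and (b). □

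Since $\alpha$ is isolated, we may assume that its matrix entries are real algebraic numbers. Let $k\subset\mathbb R$ be the field generated by these entries and all the numbers $\cos(2\pi/2^j)$. It is a finite extension of a field whose only quadratic subfield is $\mathbb Q(\sqrt2)$. Hence only finitely many square classes of $\mathbb Q$ become trivial in $k$.

**Lemma 2.2.** *Some $\omega\in\mathbb Z[\pi]$ of augmentation 0 acts under $\alpha$ as a positive integer $\nu$.*

*Proof.* The sum $\Delta=\sum(2-g-g^{-1})$ over a set of generators acts as a positive definite matrix with algebraic entries. Its minimal polynomial over $\mathbb Q$ has nonzero constant term. So $\omega=\Delta\,q(\Delta)$ works for a suitable integer polynomial $q$. □

Place $K(0)=P\,\#-P$ in $\mathbb R^3\cup\infty$ so that it is invariant under $x\mapsto-x$, agrees with the vertical axis near 0, and has one summand in each half-space. This involution lifts to an orientation-reversing map $\sigma$ of $\Sigma\,\#-\Sigma$ whose square is the deck transformation. Near the preimage of 0 it is given by $\sigma(w,z)=(iw,-z)$ on $\mathbb C\times\mathbb R$. The fundamental group at that point is $\pi*\sigma\pi$.

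Let $J_+$ be a small circle in the plane $\operatorname{Im}w=0$, centered on the positive $z$-axis, and let $J_-=\sigma J_+$. Then $\sigma J_-$ is $J_+$ with its orientation reversed.

Fix $m>0$ and write $m\omega=\sum_j\epsilon_j(g_j-1)$ with $\epsilon_j=\pm1$. The commutator subgroup of the group of $P$ is perfect and maps onto $\pi$. So we can represent the $g_j$ by loops in the upper half-space that bound disjoint embedded surfaces in the knot complement, each of which lifts to the infinite cyclic cover. Frame the loops by these surfaces. Let $H$ be the handlebody formed from a small ball around 0 by adding 1-handles along these loops and their images under the involution.

For each $j$, make a cancelling pair of finger moves on $J_+$, in the preimage of the ball and away from the axis, creating two clasps with $J_-$ of opposite signs. Then reroute the finger of sign $\epsilon_j$ over the lifted handle that represents $g_j$. Perform all $\sigma$-translates of these moves at the same time. The resulting link $J_+\cup J_-$ has the same symmetry as before. Its components are unknotted and have linking number 0.

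Let $Y(m)$ be the result of $+1$ surgery on $J_+$ and $-1$ surgery on $J_-$.

**Lemma 2.3.** *The manifold $Y(m)$ is a homology sphere diffeomorphic to $-Y(m)$. It is the 2-fold branched cover of a strongly negative amphicheiral knot $K(m)$ of Alexander polynomial 1.*

*Proof.* The linking matrix is unimodular, and $\sigma$ extends over the surgeries. Since $\sigma^2$ strongly inverts each component, the surgeries descend to tangle replacements in $S^3$ [Mo]. These produce a knot $K(m)$, and $\sigma$ descends to the required symmetry of it.

The knot $K(m)$ agrees with $K(0)$ outside $H$ and runs algebraically zero times over each handle. Use homology with $\mathbb Z[t^{\pm1}]$ coefficients. Since $K(0)$ has trivial Alexander module, $H_1(S^3-(H\cup K(0)))$ is free on the meridians of the handles. Their framed longitudes vanish in this module, because they bound surfaces that lift. By Mayer–Vietoris, the Alexander module of $K(m)$ is the quotient of $H_1(H-K(m))$ by the longitudes.

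This description is unchanged if we replace $K(0)$ by the axis and re-embed $H$ so that the longitudes bound disks. The clasps then cancel in pairs, so the new knot has branched cover $S^3$. It is therefore trivial [Wa], and the module is zero. □

**Lemma 2.4.** *For each orientation of $Y(m)$ there is a 4-manifold $C$, called a cap, with boundary $\pm Y(m)\sqcup\Sigma\sqcup-\Sigma$ and intersection form $\langle-1\rangle$. It is homotopy equivalent to $\Sigma\vee\Sigma\vee S^2$, and the two caps induce the same surjection $\pi_1Y(m)\to\pi*\sigma\pi$.*

*Suppose that an $SO_3$ local system on $C$, over a field containing $k$, is isomorphic to $\alpha$ on $j$ of the two copies of $\Sigma$ and is trivial on the rest. Then the twisted intersection form on the sphere is $-c\langle1,1,1\rangle$, where*
$$c=1+(2jm\nu)^2.$$

*Proof.* Take the trace of the two surgeries and attach a 3-handle along the connected sum sphere at the incoming end. The 2-handles give embedded spheres $S_\pm$ of square $\pm1$.

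A clasp from $J_+$ to $J_-$ with group element $g$ is carried by $\sigma$ to a clasp with group element $(\sigma g)^{-1}$. Its sign is unchanged, since both the ambient orientation and the orientation of one component are reversed. The equivariant intersection of $S_+$ with $S_-$ is therefore, up to sign,
$$m\big(\omega+\sigma^2\omega+\overline{\sigma\omega}+\overline{\sigma^3\omega}\big).$$
By Lemmas 2.1(c) and 2.2 this acts as the scalar $2jm\nu$.

Blow down $S_+$ to obtain one cap. Blow down $S_-$ and reverse orientation to obtain the other. In either case the remaining 2-handle is attached along a null-homotopic knot, and its sphere is the orthogonal complement of the one blown down. This gives the formula. □

## 3 Counting flat connections

Let $W$ be a compact oriented 4-manifold with the $\mathbb Z_2$-homology of $S^1\times S^3$ minus $l$ balls, with each boundary component of the form $\pm Y(m)$. Attach caps to obtain a negative definite manifold $V$. Then $H_2(V;\mathbb Z_2)$ is spanned by the $l$ spheres.

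Give $V$ cylindrical ends. Each cap has one *incoming* end $(-\infty,0]\times\Sigma$ and one *outgoing* end $[0,\infty)\times\Sigma$. Choose a loop $\gamma_0$ in the interior of $W$ generating $H_1(W;\mathbb Z_2)$. Surgery on $\gamma_0$ gives a negative definite manifold $V'$ with $H_1(V')$ of odd order.

Fix an incoming end $a$ and an outgoing end $b$. Let $\mathcal B$ be the space of gauge classes of connections on $V$ of topological energy zero, with limit $\alpha$ at $a$ and $b$ and limit $\theta$ at the other ends. We use weighted Sobolev spaces as in [D2]. Define $\mathcal B'$ in the same way for $V'$.

All these connections have trivial stabilizer. The anti-self-dual ones are flat and form a compact set. The self-dual curvature $F^+$ has index 3 on $\mathcal B$ and index 0 on $\mathcal B'$. A small generic perturbation therefore gives a closed 3-manifold $\mathcal M\subset\mathcal B$ and a finite subset of $\mathcal B'$. Let $n'(a,b)\in\mathbb Z_2$ count the latter.

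Let $\gamma$ be either $\gamma_0$, joined to $a$ by a tail, or an arc from $a$ to $b$. After choosing frames for $\alpha$, holonomy defines a submersion $h_\gamma:\mathcal B\to SO(3)$. Let $n(a,b;\gamma)\in\mathbb Z_2$ be the degree of $h_\gamma$ on $\mathcal M$. Equivalently, it is the mod 2 count of zeros of $F^+$ on $h_\gamma^{-1}(1)$. We use arcs only when $a$ and $b$ lie in different caps.

**Lemma 3.1.**

(a) *For each incoming end $a$, we have $\sum_b n'(a,b)=1$.*

(b) *If $\gamma_1,\gamma_2$ are arcs from $a$ to $b$ and $\gamma_1\gamma_2^{-1}$ is freely homotopic to $\gamma_0$, then*
$$n(a,b;\gamma_0)=n(a,b;\gamma_1)+n(a,b;\gamma_2).$$

*Proof.* Part (a) is the usual relation between cobordism maps and trajectories to $\theta$; see [D2] and [Da, (2.16)]. Consider the perturbed moduli space on $V'$ of energy $\kappa$, with limit $\alpha$ at $a$ and $\theta$ elsewhere. It has dimension 1, and no bubbling occurs. By Lemma 2.1(a), at an end of this moduli space a single instanton from $\alpha$ to $\theta$ escapes, either along $a$ or along an outgoing end.

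By Lemma 2.1(b), the outgoing end $b$ contributes $n'(a,b)$. If the instanton escapes along $a$, what remains has trivial limits and index $-3$, so it is reducible. As in [D1, Da], the trivial connection contributes once and each conjugate pair of nontrivial characters of $H_1(V')$ contributes twice. The total number of ends is even, which proves (a).

For (b), note that $\mathcal M$ is orientable. Indeed, $H^1(V;\mathbb Z)\to H^1(V;\mathbb Z_2)$ is onto, so all gauge transformations lift to $U(2)$ and preserve Donaldson's orientation [D1, D2]. The integer degree of maps $\mathcal M\to SO(3)$ is additive under pointwise multiplication. □

We next replace these counts by finite-dimensional ones. Let $A\subset V$ be the union of the caps and a tubular neighborhood of the loop or arc $\gamma$. Choose a fine triangulation of $(V,A)$.

Consider labelings of the edges by $SO_3$ that are flat on $A$ and are isomorphic to the prescribed connections on the ends. Modulo gauge they form a variety $U_0$ over $k$. Fixing the gauge along a suitable forest identifies $U_0$ with a product of copies of $SO_3$. The condition that $\gamma$ have holonomy 1 removes one factor. Let $U$ be the open part of this smaller product where no triangle has holonomy of trace $-1$. Put $n=\dim U=\dim U_0-3$.

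Let $C^2$ be the trivial bundle over $U$ of $\mathfrak{so}_3$-valued 2-cochains that vanish on $A$. The skew parts of the holonomies around the triangles form a section $f$ of $C^2$, not identically zero. Its zero scheme $Z$ parametrizes the flat labelings, and $Z(\mathbb R)$ is compact.

At a point $z\in Z$ the cocycles in $C^2_z$ carry the cup product form $v\cdot v'$. Both the cocycle condition and the form are algebraic in $z$.

**Lemma 3.2.** *If real points $u_j\notin Z$ tend to $z\in Z(\mathbb R)$ and $f(u_j)/|f(u_j)|\to v$, then $v$ is a cocycle and $v\cdot v=0$.*

*Over a neighborhood of $Z(\mathbb R)$ in $U(\mathbb R)$ there are a rank $n$ bundle $N$ and a bundle map $\Pi:C^2\to N$ with the following properties.*

(a) *If $z\in Z(\mathbb R)$ and $v\ne0$ is a cocycle at $z$ with $v\cdot v\ge0$, then $\Pi v\neq0$.*

(b) *The section $\Pi f$ vanishes only on $Z(\mathbb R)$, and its mod 2 Euler number is $n(a,b;\gamma)$.*

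*If $\gamma=\gamma_0$, there is also such a pair $(N,\Pi)$ with Euler number $n'(a,b)$.*

*Proof.* Choose smooth functions $\phi_i$, supported in the open stars of the vertices, with $\sum\phi_i^2=1$. When $u$ is flat, the symmetric matrix $(\phi_iu_{ij}\phi_j)$ is a rank 3 projection at each point of $V$. For $u$ near $Z(\mathbb R)$, its eigenvalues near 1 still define a subbundle of a trivial bundle. Let $\Phi(u)$ be the induced connection.

Over any simplex on which $u$ is flat, $\Phi(u)$ is the flat connection with holonomy $u$. In particular it is flat on $A$, so it extends over the ends and defines a point of $h_\gamma^{-1}(1)$. If $\gamma=\gamma_0$, it is trivial near $\gamma_0$ and also defines a point of $\mathcal B'$. Let $\mathcal X$ denote either $h_\gamma^{-1}(1)$ or $\mathcal B'$.

On a single simplex we can change gauge so that $u_{ij}=\exp\xi_{ij}$, where $\xi=O(|f|)$ and $\delta\xi=f+O(|f|^2)$. The connection form is then
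$$\textstyle\sum\xi_{ij}\,\phi_i^2\,d(\phi_j^2)+O(|f|^2).$$
The leading term is the Whitney form $\mathcal W\xi$. Recall that $\mathcal W$ is a chain map from cochains to forms and is right inverse to integration. It follows that $v$ is a cocycle, and that the curvatures of $\Phi(u_j)$, divided by $|f(u_j)|$, converge to $\mathcal Wv$. Their Chern–Weil integrals vanish, so $v\cdot v=0$.

The map $\Phi$ takes $Z(\mathbb R)$ bijectively to the zero set of $F^+$ in $\mathcal X$. Its derivative there is $\mathcal W$, which is injective modulo gauge. So $\Phi$ embeds a neighborhood of $Z(\mathbb R)$.

Suppose that a tangent vector $\eta$ to $\mathcal X$ at $\Phi(z)$ satisfies $d\eta=\mathcal Wv$ for a cocycle $v$. Then $\eta$ lies in $\mathcal W(T_zU)$. Indeed, $\eta$ is closed on $A$, so its integrals over edges define a vector $\xi\in T_zU$ with $\delta\xi=v$. The form $\eta-\mathcal W\xi$ is closed with zero periods, hence exact. In the case of $V'$, we first change $\eta$ by an exact form so that it vanishes on $D^2\times S^2$, and then regard it as a form on $V$.

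Choose a complement $\mathcal K$ to the tangent bundle of the image of $\Phi$. If $d^+\eta=0$ then $d\eta=0$ by Stokes' theorem, so $d^+$ is injective on $\mathcal K$. Since $F^+$ has index zero on $\mathcal X$, the bundle $N=\Omega^+/d^+\mathcal K$ has rank $n$. Over $Z(\mathbb R)$ put $\Pi v=[(\mathcal Wv)^+]$, and extend $\Pi$ continuously.

If $v$ is a cocycle with $\Pi v=0$, then $\mathcal Wv-d\eta$ is anti-self-dual for some $\eta\in\mathcal K$. If also $v\cdot v\geq0$, this form vanishes. Then $\eta\in\mathcal K\cap\mathcal W(T_zU)=0$, and so $v=0$. This proves (a).

By (a) and the first assertion of the lemma, $|\Pi f|\ge\epsilon|f|$ near $Z(\mathbb R)$ for some $\epsilon>0$. Use tubular coordinates $(u,\eta)$ on $\mathcal X$, with $\eta\in\mathcal K_u$. The implicit function theorem solves the component of $F^+=0$ in $d^+\mathcal K$, giving $\eta(u)=O(|f(u)|)$. The remaining component is a section of $N$ equal to $\Pi f+o(|f|)$. The linear homotopy from it to $\Pi f$ creates no new zeros. This proves (b). □

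Now work over either $k$ or $\mathbb R$. By Hironaka's theorem there is a projective birational map $\widetilde U\to U$, with $\widetilde U$ smooth, such that the preimage of $Z$ is a divisor $\sum m_iD_i$ with smooth irreducible components. The section $f$ then takes values in a line subbundle $L\subset C^2$, and its divisor is $\sum m_iD_i$.

Discard the $D_i$ that have no real points. The others have formally real function fields, and their real points are Zariski dense. By Lemma 3.2, the fibers of $L$ over them consist of cocycles of square zero.

**Lemma 3.3.** *Suppose that at the generic point of each $D_i$ we are given an $n$-dimensional space $\Lambda_i$ of cocycles containing $L$. Suppose that the form is positive semidefinite on $\Lambda_i$ at the real points of some nonempty Zariski open set. Let $D_i'\to D_i$ be projective and birational, with $D_i'$ smooth, such that $\Lambda_i$ extends to a subbundle of $C^2$. Then*
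$$n(a,b;\gamma)=\sum_i m_i\,\big\langle w_{n-1}(\Lambda_i/L),[D_i'(\mathbb R)]\big\rangle .$$
*If $\gamma=\gamma_0$, the same sum equals $n'(a,b)$.*

*Proof.* Proper birational maps of smooth varieties have mod 2 degree one on real points. So the Euler number can be computed on $\widetilde U(\mathbb R)$. Near the divisor, $\Pi$ embeds $L$ in $N$. The Euler number is therefore $\sum m_i\langle w_{n-1}(N/L),[D_i'(\mathbb R)]\rangle$.

By continuity, $\Lambda_i$ is a positive semidefinite space of cocycles at every real point of $D_i'$. By Lemma 3.2(a), $\Pi:\Lambda_i\to N$ is an isomorphism. □

To find the spaces $\Lambda_i$ we need the Witt class of the cup product over a function field.

## 4 Twisted intersection forms

Write $W(F)$ for the Witt ring of a field $F$, and $I(F)$ for the ideal of forms of even rank.

**Theorem 4.1.** *Let $F\supset k$ be a formally real field. Let $X$ be a closed connected oriented 4-manifold with $H_2(\pi_1X;\mathbb Z_2)=0$, and let $\rho:\pi_1X\to SO_3(F)$. Assume that either*

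(i) *$F$ contains $\mathbb R$, or*

(ii) *$H_3(X)$ is generated by a copy of $\Sigma$ on which $\rho$ is isomorphic to $\alpha$.*

*Then the form on $H^2(X;\rho)$ has class $3\operatorname{sign}(X)$ in $W(F)$.*

For $F=\mathbb R$ this is the twisted signature theorem. For general $F$ we use motivic homotopy theory, which is needed only in this section.

Put $F'=F(\sqrt{-1})$, which contains all roots of unity of 2-power order, and let $p:\operatorname{Spec}F'\to\operatorname{Spec}F$. Write $\mathbf 1$ for the sphere spectrum and $\mathbb T=S^1\wedge\mathbb G_m$. Connectivity refers to the homotopy $t$-structure. We use four known results.

1. **Norms** [BH, §§3–5, 13]. There is a symmetric monoidal functor $p_\otimes:SH(F')\to SH(F)$ preserving geometric realizations and very effective spectra. It takes $\Sigma^\infty_+\mathcal Y$ to $\Sigma_+^\infty$ of the Weil restriction of $\mathcal Y$, and it takes $\mathbb T$ to $\mathbb T^2$. There is a natural splitting
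$$p_\otimes(E_1\oplus E_2)=p_\otimes E_1\oplus p_\#(\bar E_1\wedge E_2)\oplus p_\otimes E_2,$$
where the bar denotes Galois conjugation and $p_\#$ is left adjoint to base change.

2. **Generalized motivic cohomology** [Ba]. The zeroth truncation of $\mathbf 1$ in the effective homotopy $t$-structure is a spectrum $\widetilde H\mathbb Z$. The sections of $\mathbb T^2\wedge\widetilde H\mathbb Z$ over $F'$ have no homotopy below degree 2, and
$$\pi_2=K_2^{MW}(F'),\qquad\pi_3=H^1(F';\mathbb Z(2)),\qquad\pi_4=H^0(F';\mathbb Z(2)).$$

3. **Weight two** [Lv, MS, Su]. The group $\pi_4$ is 2-divisible. The group $\pi_3=K_3^{\rm ind}(F')$ has torsion subgroup $H^0(F';\mathbb Q/\mathbb Z(2))$, so for our $F'$ its 2-primary torsion is divisible. If $F'\supset\mathbb C$, then $\pi_3$ itself is divisible.

4. **$L$-theory.** There is a motivic spectrum $KW$ representing $L$-theory [CHN]. Its sections $L(F)$ have homotopy $W(F)$ in degrees divisible by 4 and zero otherwise. A local system of forms on $X$ has a class in $L(F)^0(X)$. The Witt class of its intersection form is the pairing of this class with the $L$-theory fundamental class of $X$ [Ra, §16]; see also [RW].

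*Proof of Theorem 4.1.* We first note that $H^2(\pi_1X;M)_{(2)}=0$ whenever $\pi_1X$ acts on $M$ through a finite 2-group $G$. To see this, choose a map from a free group to $\pi_1X$ that is an isomorphism on $H_1(\,\cdot\,;\mathbb Z_2)$. The relative chain complex is exact modulo 2 through degree 2. It is then split exact in those degrees over the local ring $\mathbb Z_{(2)}[G]$.

*Step 1: the local system as a norm.* Let $\mathbb H_F$ be Hamilton's quaternions over $F$, so that $SO_3(F)=\mathbb H_F^\times/F^\times$. The obstruction to lifting $\rho$ lies in $H^2(\pi_1X;F^\times)$ and is killed by 2, so it vanishes. Thus $\rho$ lifts to $\mathbb H_F^\times\subset GL_2(F')$. We obtain a rank 2 local system $\mathcal E$ over $F'$ whose determinant comes from a rank 1 local system $\ell$ over $F$.

For a line $\ell$ over $F$, let $\mathcal Y_\ell\simeq BSL_2$ classify rank 2 bundles over $F'$-schemes with determinant $\ell$. It is pointed by $\mathcal O\oplus\ell$. For such a bundle $E$, the hermitian elements of $E\otimes\bar E\otimes\ell^{-1}$ carry the determinant form. Call this rank 4 quadratic bundle $Q(E)$. Then
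$$Q(\mathcal E)=\langle1\rangle\perp-\rho,$$
while $Q(\mathcal O\oplus\ell)$ is the sum of a hyperbolic plane and $-\langle1,1\rangle$.

Write $\Sigma^\infty_+\mathcal Y_\ell=\mathbf 1\oplus B$. As $\ell$ varies over $X$, $B$ is a local system of motivic spectra, and $\mathcal E$ gives a section $(1,u)$ of $\mathbf 1\oplus B$. The construction $Q$ gives a map of local systems
$$p_\otimes(\mathbf 1\oplus B)=\mathbf 1\oplus p_\#B\oplus p_\otimes B\longrightarrow KW.$$

On the first summand this is the constant $-2$. On the second it is null. Indeed, by adjunction this can be checked over $F'$, where the map is given by $E\otimes(\mathcal O\oplus\ell)\otimes\ell^{-1}$, which is naturally hyperbolic. Let $\varphi$ be the map on the third summand. In $L(F)^0(X)$ we obtain
$$[\rho]=3-\varphi\circ p_\otimes(u).$$
It suffices to show that the last term is zero.

*Step 2: truncation.* Since $SL_2\simeq S^1\wedge\mathbb G_m^{\wedge2}$, the bar filtration of $B$ has quotients $\mathbb T^{2j}$ for $j\ge1$. So $B=\mathbb T^2\wedge B'$, where $B'$ is very effective with zeroth effective truncation $\widetilde H\mathbb Z$. Truncating gives a map of local systems $B\to B_0$, where $B_0$ has stalk $\mathbb T^2\wedge\widetilde H\mathbb Z$.

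The spectrum $p_\otimes B=\mathbb T^4\wedge p_\otimes B'$ is 4-connective. We claim that the cofiber of $p_\otimes B\to p_\otimes B_0$ is 6-connective.

The fiber $E$ of $B'\to\widetilde H\mathbb Z$ is a suspension of a very effective spectrum. Writing a suspension as a bar construction shows that $p_\otimes(E^{\oplus j})$ is 1-connective. Now write $\widetilde H\mathbb Z$ as the realization of $B'\oplus E^{\oplus\bullet}$. By the splitting in (1), the cofiber of $p_\otimes B'\to p_\otimes\widetilde H\mathbb Z$ is the realization of 1-connective spectra with zero in simplicial degree 0. It is therefore 2-connective, which proves the claim.

It follows that $\varphi$ lifts to $\tau_{\ge4}KW$, and that its composite with the projection to the fourth homotopy object factors through $p_\otimes B_0$. Since $X$ has dimension 4, this projection induces an isomorphism on homotopy classes of sections, both groups being $H^4(X;W(F))=W(F)$. We have thus defined a function
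$$\vartheta:\pi_0\Gamma(X;B_0)\to W(F).$$
It suffices to prove that $\vartheta(u_0)=0$, where $u_0$ is the image of $u$.

By functoriality $\vartheta(dx)=p_\otimes(d)\,\vartheta(x)$ for each integer $d$, where $p_\otimes(d)\in GW(F)$ has rank $d^2$. For $d=2$ this factor lies in $I(F)$. For odd $d$ it is a unit modulo every power of $I(F)$. Moreover $\bigcap_j I(F)^j=0$ by [AP]. So it is enough to show that an odd multiple of $u_0$ is divisible by every power of 2.

*Step 3: divisibility.* We use the Atiyah–Hirzebruch spectral sequence, whose relevant terms are $H^j(X;\pi_j)$ for $j=2,3,4$.

Scaling $\ell$ by a square acts trivially on $B$ up to homotopy, as one sees by scaling the rank 2 bundle. Hence the monodromy on $\pi_2$ factors through a finite 2-group. On $\pi_3$ and $\pi_4$ it acts through the automorphisms $\pm1$ of motivic cohomology. The sign is $+1$, because every scalar becomes a square over an algebraic closure.

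The class $u_0$ is pulled back from $B\pi_1X$. By the opening remark, its component in $H^2(X;\pi_2)$ has odd order. An odd multiple of $u_0$ therefore lifts to the 3-connective cover of the spectrum of sections. The group containing this lift is an extension of $H^3(X;\pi_3)=H_1(X)\otimes\pi_3$ by a quotient of the 2-divisible group $\pi_4$. In case (i) this whole group is 2-divisible, and we are done.

In case (ii), restriction from $H^3(X;\pi_3)$ to $H^3(\Sigma;\pi_3)$ is injective modulo odd torsion. The local system $\mathcal E|_\Sigma$ factors through an extension $\Gamma$ of the $(3,5,7)$ triangle group by $\pm1$, and $H_3(\Gamma;\mathbb Q)=0$. As $\Sigma$ is stably a 3-sphere, $u_0|_\Sigma$ is torsion. After a further odd multiple, the component of our lift in $H_1(X)\otimes\pi_3$ is 2-primary torsion. The 2-primary torsion subgroup is divisible by (3), so its preimage in the extension is 2-divisible. □

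## 5 Consequences for the counts

We return to the notation of Section 3. Let $c_1,\dots,c_l$ be the integers that Lemma 2.4 assigns to the caps for the chosen ends $a$ and $b$. Thus $c_j=1$ unless the $j$th cap contains $a$ or $b$.

**Lemma 5.1.** *Let $z$ be a point of $Z$ with values in a field $F$. The radical of the form on cocycles at $z$ is $\delta(T_zU_0)$. For some $h\geq0$, the radical has dimension $n-h$ and the nondegenerate quotient has dimension $2h$.*

*If $F$ is formally real, and either $F\supset\mathbb R$ or $\gamma=\gamma_0$, then this quotient has Witt class $\sum_j(\langle c_j\rangle-\langle1\rangle)$.*

*Proof.* Let $\rho$ be the local system at $z$ and put $h^i=\dim H^i(V;\rho)$. The form on $H^2(V;\rho)=H^2(V,\partial V;\rho)$ is nondegenerate. The spheres in the caps span a nondegenerate subspace $S$ of dimension $3l$.

The cocycles vanishing on $A$ map onto $S^\perp$. The kernel is $\delta(T_zU_0)$, which has dimension $n+3-h^1$. We have $\chi(V)=-l$ and $h^0=0$, and duality gives $h^3=h^1+3(2l-2)$. Hence $h^2=2h^1+3l-6$, and the first statement holds with $h=h^1-3$.

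For the second statement, close up $V$ as follows. Glue $a$ to $b$, and fill the other ends with simply connected plumbings. The local system extends, and mod 2 second homology is spanned by spheres. If $F\supset\mathbb R$, Theorem 4.1(i) applies. If $\gamma=\gamma_0$, first do surgery on $\gamma_0$. The local system extends over the trace of this surgery, so the Witt class is unchanged, and then Theorem 4.1(ii) applies.

Subtracting the contributions of the plumbings gives $[H^2(V;\rho)]=-3l$. Hence $[S^\perp]=3\sum(\langle c_j\rangle-\langle1\rangle)$. Each $c_j$ is a sum of two squares, so $2\langle c_j\rangle=2\langle1\rangle$, and the factor 3 can be dropped. □

**Lemma 5.2.** *We have $n'(a,b)=n(a,b;\gamma_0)$. Moreover, $n(a,b;\gamma)$ is determined by $U$, the section $f$, and the cocycles with their form. It is unchanged if the form is replaced by its negative.*

*Proof.* Work over $\mathbb R$, where the Witt class in Lemma 5.1 is zero. At the generic point of each $D_i$, the line $L$ then lies in a totally isotropic space of cocycles of dimension $n$. Use these spaces in Lemma 3.3. They remain totally isotropic when the form changes sign. □

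**Lemma 5.3.** *If $c_1\cdots c_l$ is not a square in $k$, then $n'(a,b)=0$.*

*Proof.* Work over $k$, with $\gamma=\gamma_0$. At most two of the $c_j$ differ from 1. So the Witt class in Lemma 5.1 is $q=\langle c,-c'\rangle$, where $c$ and $c'$ are positive integers and $cc'$ is not a square in $k$.

We will choose $\Lambda_i$ so that each term in Lemma 3.3 vanishes. By [BoH], that term is the number of real points, modulo 2, of any zero-cycle representing the top Chern class of $\Lambda_i/L$. A closed point of even degree over $k$ has an even number of real points. So it suffices to find a representative supported on closed points whose residue fields contain $\sqrt{cc'}$.

Let $F$ be the function field of $D_i$. If $\sqrt{cc'}\in F$, then $q$ is hyperbolic over $F$, and we take $\Lambda_i$ totally isotropic. Since $D_i'$ is normal, $\sqrt{cc'}$ is a regular function on it and lies in every residue field.

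Suppose now that $\sqrt{cc'}\notin F$. Choose a maximal totally isotropic space $\mathcal I$ of cocycles containing $L$. It has dimension $n-1$. If $\mathcal J$ denotes the space of cocycles orthogonal to $\mathcal I$, then $\mathcal J/\mathcal I\cong q$. Choose $v\in\mathcal J$ with $v\cdot v=c$ and put $\Lambda_i=\mathcal I+Fv$. The form on $\Lambda_i$ is positive semidefinite. Choose $D_i'$ so that both $\mathcal I$ and $\Lambda_i$ extend to subbundles.

The image of the bundle map $\delta:TU_0\to C^2$ lies in $\mathcal I$ generically, hence everywhere. By Lemma 5.1, at every point of $D_i'$ the cocycles orthogonal to $\mathcal I$ form a space of dimension $n+1$, with nondegenerate quotient by $\mathcal I$. Thus $\mathcal J/\mathcal I$ extends to a nondegenerate quadratic bundle of rank 2 and discriminant $cc'$.

Let $\Delta$ be a prime divisor of $D_i'$ whose function field does not contain $\sqrt{cc'}$. The reduction of $\mathcal J/\mathcal I$ along $\Delta$ is anisotropic. If $v$, regarded as a section of this bundle, had a pole along $\Delta$, its leading term would be isotropic. It has no zero there either, because $v\cdot v=c$.

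So the divisor of $v$, as a rational section of $\Lambda_i/\mathcal I$, involves only prime divisors whose function fields contain $\sqrt{cc'}$. We have
$$c_{n-1}(\Lambda_i/L)=c_{n-2}(\mathcal I/L)\,c_1(\Lambda_i/\mathcal I).$$
This class can be computed on the normalizations of those divisors, where every closed point has even degree over $k$. □

## 6 An infinite 2-torsion summand

**Definition.** Choose positive integers $m_1,m_2,\dots$ such that, with $t_i=2m_i\nu$, none of the numbers
$$1+4t_i^2,\qquad(1+t_i^2)(1+t_j^2)\quad(i\ne j)$$
is a square in $k$. Put $Y_i=Y(m_i)$ and $K_i=K(m_i)$.

**Lemma 6.1.** *Such a choice is possible.*

*Proof.* Given the earlier $m_j$, take distinct large primes $p,p'\equiv1\pmod4$. They should divide neither $2\nu$ nor any earlier $1+t_j^2$, and they should not occur in the finitely many square classes of $\mathbb Q$ that become trivial in $k$. By the Chinese remainder theorem, choose $m_i$ so that $p$ divides $1+4t_i^2$ exactly once and $p'$ divides $1+t_i^2$ exactly once. □

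Let $\Theta_2$ be the $\mathbb Z_2$-homology cobordism group of $\mathbb Z_2$-homology 3-spheres.

**Theorem 6.2.** *The classes of the $Y_i$ are linearly independent in $\Theta_2/2\Theta_2$.*

*Proof.* Suppose not. After renumbering, $Y_1\#\cdots\#Y_r$ is $\mathbb Z_2$-homology cobordant to $M\#M$ for some $M$ and some $r\ge1$. Splitting the connected sums gives a manifold $W_0$, with the $\mathbb Z_2$-homology of a multiply punctured 4-sphere, whose boundary consists of $Y_1,\dots,Y_r$ and two copies of $-M$.

Glue $W_0$ to $-W_0$, attaching the first copy of $M$ in each to the second copy in the other. The result $W$ has the $\mathbb Z_2$-homology of $S^1\times S^3$ minus $2r$ balls. Exchanging the two halves is a free orientation-reversing involution $\iota$ of $W$.

Form $V$ as in Section 3, and let $a$ be the incoming end of the cap on $Y_1$. We show that $n'(a,b)=0$ for every outgoing end $b$. This contradicts Lemma 3.1(a).

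If $b$ lies in the same cap as $a$, the product of the $c_j$ is $1+4t_1^2$. If $b$ lies in the cap on $Y_j$ or on $\iota Y_j$, with $j\ne1$, the product is $(1+t_1^2)(1+t_j^2)$. In both cases Lemma 5.3 applies.

It remains to consider the outgoing end $b$ of the cap on $\iota Y_1$. Since $\iota$ reverses orientation, $a$ and $b$ correspond to the same free factor of $\pi*\sigma\pi$. So $\iota$ preserves the prescribed local systems on $\partial W$.

Choose a point $y\in Y_1$ and an arc in $W$ from $y$ to $\iota y$ that crosses one copy of $M$ once and misses the other. This arc and its image under $\iota$ form a loop generating $H_1(W;\mathbb Z_2)$. We take $\gamma_0$, from the start, to be this loop pushed into the interior. Extend the two arcs by the same paths in the caps to get arcs $\gamma_1,\gamma_2$ from $a$ to $b$. Choose frames at $a$ and $b$ whose transports to $y$ and $\iota y$ correspond under $\iota$.

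For these ends, the flat connection on each cap is unique up to gauge, and it has the same automorphisms as its restriction to $\partial W$. The data in Lemma 5.2 are therefore determined by $W$, its boundary local systems, and the arc. The involution $\iota$ carries the data for $\gamma_1$ to the data for $\gamma_2$ and changes the sign of the form. Hence $n(a,b;\gamma_1)=n(a,b;\gamma_2)$. By Lemmas 5.2 and 3.1(b),
$$n'(a,b)=n(a,b;\gamma_0)=n(a,b;\gamma_1)+n(a,b;\gamma_2)=0.\qquad\square$$

**Corollary 6.3.** *The homology spheres $Y_i$ generate a direct summand of $\Theta$ isomorphic to $\mathbb Z_2^\infty$, and $\Theta\cong\mathbb Z^\infty\oplus\mathbb Z_2^\infty\oplus G$ for some group $G$.*

*The knots $K_i$, which have Alexander polynomial 1, generate a direct summand of $\mathcal C$ isomorphic to $\mathbb Z_2^\infty$. It is also a summand of the groups of algebraically slice knots and of topologically slice knots.*

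*Proof.* Extend the $Y_i$ to a basis of the vector space $\Theta_2/2\Theta_2$. This gives a homomorphism $\Theta_2\to\mathbb Z_2^\infty$ taking $Y_i$ to the $i$th basis element. Compose it with the natural map $\Theta\to\Theta_2$, or with the branched cover map $\mathcal C\to\Theta_2$.

By Lemma 2.3, $Y_i$ and $K_i$ have order at most 2 in $\Theta$ and $\mathcal C$ respectively. So both compositions split, and the second splitting restricts to any subgroup containing the $K_i$.

Finally, the surjection $\Theta\to\mathbb Z^\infty$ of [DHST] vanishes on torsion, so it splits off $\mathbb Z^\infty$ from the complementary summand. □
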